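\documentclass[]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumerate}
\DeclareMathOperator{\EXP}{Exp}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Int}{int}
\def\N{\mathbb N}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\P{\mathbb P}
\def\Q{\mathcal Q}
\def\Cd#1{(\C^{#1},0)}
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{Remark}{Remark}

\title[Stable sets with almost no interior]
{Stable sets of density one with almost no interior for two-dimensional biholomorphisms}
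\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the behavior of the typical orbit near the origin for an open set of germs $F\in\Diff\Cd2$ tangent to the identity, defined by a condition on the quadratic part alone. None of the characteristic directions of these germs is attracting, yet the points attracted by the origin have Lebesgue density one there. If the real parts of two Camacho--Sad indices have a rational ratio, most of these points fall into parabolic domains. If the ratio is irrational, the interior of the non-escaping set has density zero. In this case, which is the typical one, no countable family of stable manifolds captures the stable orbits, whatever the higher order terms are, and the corresponding quadratic endomorphisms of $\P^2$ have Julia sets of positive volume. We also prove, in any dimension, that every orbit converging fast enough to an isolated fixed point tangent to the identity lies eventually on a parabolic curve.
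\end{abstract}

\maketitle

\section{Introduction}

Consider $F\in\Diff\Cd\nu$, represented by an injective holomorphic map on a small open ball $V$ centered at the origin. We call an orbit \emph{stable} if it stays in $V$ and tends to $0$. As in \cite{LRRS}, a \emph{stable manifold} is a locally closed analytic submanifold $S\subset V$ with $F(S)\subset S$ whose orbits are all stable. A connected stable manifold avoiding the origin is a \emph{parabolic curve} if it is one-dimensional and simply connected, and a \emph{parabolic domain} if it is open.

For $\nu=1$, finitely many stable manifolds account for all stable orbits. When $F\neq\id$ is tangent to the identity, they are the attracting petals of Leau and Fatou. When the multiplier is irrationally neutral, P\'erez-Marco \cite{Per} showed that there is no non-trivial stable orbit.

Much of the theory for $\nu=2$ seeks an analogous picture. Ueda \cite{Ued1,Ued2} obtained it for semi-hyperbolic germs. For germs tangent to the identity, stable manifolds along characteristic directions were constructed by \'Ecalle \cite{Eca}, Hakim \cite{Hak}, Abate \cite{Aba}, Vivas \cite{Viv}, and L\'opez-Hernanz and Rosas \cite{LR1}, among others; see \cite{Lop} for a recent survey. L\'opez-Hernanz, Raissy, Rib\'on and Sanz-S\'anchez \cite{LRRS} proved that the orbits asymptotic to a formal invariant curve, on which $F$ is attracting or rationally neutral and non-periodic, are captured by finitely many stable manifolds. This was extended to all dimensions in \cite{LRSV}.

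These results leave two questions open for a germ tangent to the identity with an isolated fixed point. Can \emph{all} stable orbits be captured by finitely, or at least countably, many stable manifolds? And what does a typical orbit near the origin do? In this paper we answer the first question in the negative, and we answer the second one for an open set of germs.

\strut

A quadratic homogeneous map of $\C^2$ with exactly three characteristic directions is linearly conjugate to
\begin{equation}\label{eq:P}
P_\beta(x,y)=\Bigl(x\bigl(\beta_2x+(\beta_1-1)y\bigr),\ y\bigl((\beta_2-1)x+\beta_1y\bigr)\Bigr)
\end{equation}
for some $\beta=(\beta_1,\beta_2)\in\C^2$. Put $\beta_3=1-\beta_1-\beta_2$. The numbers $-\beta_j$ are the Camacho--Sad indices of the exceptional divisor at the three directions, and the numbers $-1/\beta_j$ are Hakim's directors. Thus an open condition on $\beta$ defines an open set of quadratic parts.

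We say that a set has \emph{density one} if it contains a measurable set $A$ such that $\vol(A\cap B_\delta)/\vol(B_\delta)\to1$ as $\delta\to0$, where $B_\delta$ is the ball of radius $\delta$ about the origin. A set has \emph{density zero} if its complement has density one. We denote by $K$ the \emph{non-escaping set}, consisting of the points whose forward orbit stays in $V$.

\begin{Theorem}\label{th:main}
There exists $\eta_0>0$ with the following property. Suppose that
\begin{equation}\label{eq:open}
|\beta_1-10i|<\eta_0,\quad|\beta_2+10i|<\eta_0,\quad a:=\Real\beta_1>0,\quad b:=\Real\beta_2>0,
\end{equation}
and let $F(z)=z+P_\beta(z)+O(|z|^3)$ be any germ with quadratic part $P_\beta$.
\begin{enumerate}[(i)]
\item The points whose orbit is stable, has no tangent direction and is eventually contained in a parabolic curve form a set of density one.
\item If $a/b$ is irrational, then $\Int K$ has density zero. If moreover $F=\EXP(P_\beta)$, then $\Int K$ is empty.
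\item If $a/b$ is rational, then the points of $K$ whose orbit enters a parabolic domain form a set of density one.
\end{enumerate}
\end{Theorem}

Under \eqref{eq:open} the three directors have negative real part. So Hakim's theory \cite{Hak} provides three parabolic curves and no parabolic domain. Theorem~\ref{th:main} shows that the stable set is nevertheless as large in measure as in dimension one. It also shows that its topology depends on arithmetic: cases (ii) and (iii) both occur on dense sets of parameters, and (ii) has full measure.

\begin{Corollary}\label{cor:main}
Assume \eqref{eq:open} with $a/b$ irrational.
\begin{enumerate}[(i)]
\item For any germ $F$ with quadratic part $P_\beta$ and any countable family of stable manifolds of $F$, the points whose orbit is stable and never meets the family form a set of density one.
\item The Julia set of the endomorphism of $\P^2$ defined by $z\mapsto z+P_\beta(z)$ has density one at the origin. In particular it has positive volume.
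\end{enumerate}
\end{Corollary}

\begin{Remark}
The germ $z\mapsto-F^{-1}(-z)$ also has quadratic part $P_\beta$. Hence, on a set of density one, both the forward and the backward orbit converge to the origin. In this sense Theorem~\ref{th:main} is a flower theorem in measure. We have not computed $\eta_0$. We do not know whether, in case (ii), special higher order terms can create some thin parabolic domains.
\end{Remark}

The mechanism can be seen in the flow of the vector field $P_\beta$, studied in Sections~\ref{sec:flat} and~\ref{sec:trap}. In the coordinates $v=\log(x/y)$ and $q=1/(x-y)$ it reads
$$
\dot v=1/q,\qquad\dot q=g(v),
$$
where $g$ is close to the constant $10i$ except near its pole $v=0$ on the cylinder $\C/2\pi i\Z$. So $q$ grows linearly and the trajectory approaches the origin, while $v$ winds around the cylinder. In a suitable multivalued coordinate the path of $v$ is a straight line. At each turn its direction changes by $2\pi a$ or by $-2\pi b$, according to the side on which it passes the pole, and this steers it back towards the pole. If $a/b$ is irrational, the sequence of sides cannot become periodic. As a result, a dense set of trajectories hit the pole and escape. On the other hand, the neighborhoods of the pole that have to be avoided shrink faster than the number of possible sequences grows, so most trajectories survive.

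In Section~\ref{sec:tame} we transfer this description to $F$. The parabolic curves of Theorem~\ref{th:main} come from the following general result, proved in Section~\ref{sec:curves}. It makes no assumption on directions or on formal invariant curves.

\begin{Theorem}\label{th:curves}
Let $F(z)=z+O(|z|^{k+1})$, with $k\ge1$, be an element of $\Diff\Cd\nu$ having an isolated fixed point at the origin. If $\{z_j\}$ is a non-trivial orbit such that $|z_j|^k=O(j^{-\alpha})$ for some $\alpha>1/2$, then $\{z_j\}$ is eventually contained in a parabolic curve.
\end{Theorem}

The proofs of Theorem~\ref{th:main} and Corollary~\ref{cor:main} are completed in Section~\ref{sec:conclusion}. We close the introduction with the earlier work that is closest to ours.

- Abate and Tovena \cite{AT} showed that the real trajectories of a homogeneous vector field project to geodesics of a meromorphic connection on $\P^1$. The straight lines used below are these geodesics. The unperturbed case $\beta=(10i,-10i)$ is a dilation cylinder in the sense of \cite{DFG}. Geodesics with complicated limit sets appear in \cite{NST}.

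- Stable orbits without a tangent direction go back to Rivi \cite{Riv}. Parabolic domains made of such orbits have been found by Astorg and Boc Thaler \cite{ABT}, Buff and Raissy \cite{BR}, and Boc Thaler \cite{Boc}. The domains in Theorem~\ref{th:main}(iii) are of this spiralling kind. The stable orbits in (ii) are typically not in any such domain.

- Flower theorems describing a whole neighborhood have been proved by L\'opez-Hernanz and Rosas \cite{LR2} and by Morvan \cite{Mor} for reduced germs with non-isolated fixed points. There the description is given by open petals.

- The phenomenon in (ii) is a holomorphic instance of the riddled basins of Alexander, Yorke, You and Kan \cite{AYYK}. It cannot occur at a fixed point in dimension one. Julia sets of positive area do exist in dimension one, by Buff and Ch\'eritat \cite{BC}, and they give examples in dimension two by taking products. The mechanism in Corollary~\ref{cor:main} is different, and it works for almost every parameter in an open subset of the family $\id+P_\beta$.

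- The proof of Theorem~\ref{th:curves} uses exponentially accurate interpolation of a map close to the identity. This idea is due to Neishtadt \cite{Nei}, and we follow the discrete version of Gelfreich and Vieiro \cite{GV}.

\section{Quadratic vector fields and flat coordinates}\label{sec:flat}

Let $P$ be a quadratic homogeneous map with exactly three characteristic directions, that is, lines that $P$ maps into themselves. We may take these lines to be $x=0$, $y=0$ and $x=y$. Then $P=(xm_1,ym_2)$, where $m_1,m_2$ are linear forms and $m_1-m_2$ is a non-zero multiple of $x-y$. After a homothety we have $m_1-m_2=x-y$, which is \eqref{eq:P}. If $\beta_1\beta_2\beta_3\ne0$, then $P_\beta$ vanishes only at the origin, and the origin is an isolated fixed point of every germ with quadratic part $P_\beta$.

From now on we put
$$
\omega=\beta_1+\beta_2,\qquad\eta=\max\{|\beta_1-10i|,|\beta_2+10i|\},\qquad r=\sqrt\eta,
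$$
and we assume that $a,b>0$ and that $\eta$ is small. In particular $|\omega|\le2\eta$. The letters $C$ and $c$ denote positive constants which may change from line to line. In this section they do not depend on $\eta$. We write $X\asymp Y$ if $c\le X/Y\le C$.

Outside the three lines we use the coordinates $v=\log(x/y)$ and $q=1/(x-y)$. We usually lift $v$ to $\C$. We call the points of $2\pi i\Z$ the \emph{poles}, and we put $d(v)=\min\{1,\dist(v,2\pi i\Z)\}$. As long as $\Real v$ is bounded, the point $z=(x,y)$ satisfies
\begin{equation}\label{eq:size}
|x|\asymp|y|\asymp|z|\asymp\frac1{|q|\,d(v)}.
\end{equation}
The derivative of $x-y$ along the vector field $P_\beta$ is $(x-y)(\beta_2x+\beta_1y)$. Hence the flow is
\begin{equation}\label{eq:flow}
\dot v=\frac1q,\qquad\dot q=g(v):=\beta_1+\omega\,\frac{e^v}{1-e^v},
\end{equation}
and $|g(v)-10i|\le C\eta/d(v)$. A \emph{trajectory} is a solution of \eqref{eq:flow} for real time $t\ge0$. If $(v(t),q(t))$ is a solution, so is $(v(t/\lambda),\lambda q(t/\lambda))$ for every $\lambda\in\C^*$. In particular, the path followed by $v$ depends only on $v_0$ and $\arg q_0$.

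Consider the multivalued functions
$$
f(v)=e^{\beta_1v}(1-e^v)^{-\omega},\qquad\tau(v)=\int f(v)\,dv,\qquad H=\frac{f(v)}q.
$$
Since $f'/f=g$, along every solution
\begin{equation}\label{eq:flat}
H\text{ is constant}\qquad\text{and}\qquad\tau(v(t))=\tau(v_0)+tH.
\end{equation}

\begin{lemma}\label{lem:inverse}
There is $c_0>0$ such that, for any $v\notin2\pi i\Z$ and any branch of $\tau$ at $v$, the local inverse of $\tau$ is defined on the disc of center $\tau(v)$ and radius $c_0d(v)|f(v)|$. Its values $v'$ satisfy $|v'-v|\le d(v)/10$ and $|f(v')/f(v)-1|\le1/10$.
\end{lemma}

\begin{proof}
Since $|f'/f|\le C/d$, we have $|\tau'/f(v)-1|\le1/10$ on a disc of center $v$ and radius $c\,d(v)$. So $\tau$ is injective on this disc, and its image contains a disc of the stated size.
\end{proof}

Let us look at a pole, say $v=0$. For $|v|\le1/2$ we have $f(v)=v^{-\omega}u(v)$, where $u$ is holomorphic and $u(v)/u(0)=e^{O(v)}$. Integrating term by term, every branch of $\tau$ can be written as
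\begin{equation}\label{eq:pole}
\tau(v)=p+\frac{u(0)}{1-\omega}\,v^{1-\omega}\bigl(1+O(v)\bigr),\qquad\text{so that}\qquad|\tau(v)-p|\le C|v||f(v)|.
\end{equation}
We call $p$ the \emph{value} of the branch at the pole. It does not change when $v$ turns around the pole.

\begin{lemma}\label{lem:passage}
Consider a trajectory starting at $(v_0,q_0)$ with $0<|v_0|\le r$, and put $A=\log|v/v_0|$. As long as $|v|\le r$, the continuous determinations satisfy
$$
|\arg(v/v_0)|\le\tfrac72+3\eta|A|,\qquad|\log(q/q_0)|\le Cr+3\eta|A|.
$$
After a finite time the trajectory either leaves the disc $|v|\le r$ or tends to the pole. If $|v_0|=r$, this time is at most $Cr|q_0|$.
\end{lemma}

\begin{proof}
By \eqref{eq:flat} and \eqref{eq:pole}, the point $\tau-p$ moves along a straight segment which avoids $0$. Its argument therefore changes by less than $\pi$. Hence
$$
\bigl|\Imag\bigl((1-\omega)\log(v/v_0)\bigr)\bigr|\le\pi+Cr,
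$$
which gives the first inequality. The second one follows from
$$
\log(q/q_0)=\log\bigl(f(v)/f(v_0)\bigr)=-\omega\log(v/v_0)+O(r).
$$
We deduce that $|\tau-p|\asymp|H||v||q|\le C|H||q_0||v|e^{3\eta|A|}$. This quantity is bounded, and it is at most $Cr|H||q_0|$ if $|v_0|=r$. Since $\tau$ moves with speed $|H|$, the assertions about the time follow. If the trajectory ceases to exist inside the disc, then $v$ comes arbitrarily close to $0$. In that case $\tau-p$ tends to $0$, and so does $v$.
\end{proof}

In the second case of the lemma we say that the trajectory \emph{hits} the pole. Then $|z|\to\infty$ in finite time, by \eqref{eq:size}. The branches of $\tau$ take countably many values at the poles. So, by \eqref{eq:flat}, for each $v_0$ only countably many values of $\arg q_0$ lead to a hit.

A \emph{passage} is a maximal time interval during which $d(v)<r$. Outside the passages we parametrize a trajectory by the arclength $s$ of $v$, and we regard the passages as jumps. Writing $q=i|q|e^{i\psi}$, we get
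$$
\frac{dv}{ds}=-ie^{-i\psi},\qquad\frac{d\log q}{ds}=g(v)\frac{dv}{ds},\qquad\frac{dt}{ds}=|q|.
$$
The \emph{unperturbed system} is obtained by replacing $g$ with $10i$. It has no jumps, and it satisfies
\begin{equation}\label{eq:unperturbed}
\frac{d\psi}{ds}=-10\sin\psi,\qquad\log q-10iv=\text{constant}.
\end{equation}

\begin{lemma}\label{lem:approx}
Consecutive passages are separated by an arclength of at least $1/12$. Given $L>0$, consider a trajectory starting with $d(v_0)\ge r$. For $0\le s\le L$, and until it hits a pole, the quantities $v$, $\log q$ and $t/|q_0|$ differ by at most $C_Lr$ from those of the unperturbed solution with the same initial data.
\end{lemma}

\begin{proof}
Outside the passages we have $|g-10i|\le Cr$, so the curve $v(s)$ has curvature at most $11$. The square of the distance to a pole is then convex in $s$ while this distance lies between $r$ and $1/11$. Thus, after a passage, the distance increases up to $1/11$. This proves the first assertion. By Lemma~\ref{lem:passage}, a complete passage changes $v$ and $\log q$ by $O(r)$ and lasts a time $O(r|q|)$. There are at most $12L+1$ passages, and Gronwall's inequality concludes the proof.
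\end{proof}

\section{Homogeneous case: the trapping region}\label{sec:trap}

In this section we describe the trajectories that start in the open cone
$$
W=\bigl\{\pi<\Imag v<\pi+1,\ |\psi|<1/20\bigr\},
$$
and we show that almost every trajectory reaches $W$. For $j\in\Z$, consider the line $L_j=\{\Imag v=\pi-2\pi j\}$. The only pole between $L_j$ and $L_{j+1}$ is $-2\pi ij$.

\begin{lemma}\label{lem:turn}
Suppose that a trajectory is at $(v_j,q_j)$, with $v_j\in L_j$ and $|\psi|\le1/10$. Then it either hits the pole $-2\pi ij$ or reaches $L_{j+1}$, within a time $C|q_j|$. In the meantime there is at most one passage, $\Imag v$ decreases outside it, and
$$
|\Real v-\Real v_j|\le\tfrac1{50},\qquad c\,d(v)^{1/100}\le|q/q_j|\le C\,d(v)^{-1/100}.
$$
If it reaches $L_{j+1}$, it does so after a time at least $c|q_j|$, with $|\psi|\le1/20$ and $e^{62}\le|q_{j+1}/q_j|\le e^{63}$.
\end{lemma}

\begin{proof}
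By \eqref{eq:unperturbed}, along the unperturbed solution $|\psi|$ decreases and $\Real v$ changes by at most $1/100$. This solution crosses $L_{j+1}$ transversally, with $|\psi|<1/100$ and with $|q|$ multiplied by $e^{20\pi}$. Now apply Lemma~\ref{lem:approx}, and use Lemma~\ref{lem:passage} during the passage.
\end{proof}

We call this piece of trajectory the \emph{$j$-th turn}. A trajectory starting in $W$ reaches $L_0$ with $|\psi|\le1/10$. It then makes turns $j=0,1,2,\dots$ for as long as it does not hit a pole. We denote by $h_j$ and $\psi_j$ the values of $\Real v$ and $\psi$ on $L_j$.

Let us follow the branches of $f$ and $\tau$. On the strip $0<\Imag v<2\pi$, let $f_*$ be the branch of $f$ for which $\log(1-e^v)$ is real on $L_0$. Let $\tau_*$ be its primitive with value $0$ at the pole $0$. We always start with these branches. On $L_j$ the continuation of $\log(1-e^v)$ has imaginary part $2\pi M_j$, where $M_j\in\Z$ and $M_0=0$. Put $m_j=M_{j+1}-M_j$. Then
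\begin{equation}\label{eq:m}
m_j=0\ \text{ if }h_j\le-1,\qquad m_j=-1\ \text{ if }h_j\ge1,\qquad|m_j|\le2\ \text{ always}.
\end{equation}
The first two assertions hold because $|e^v|<1$, respectively $|e^v|>1$, during the turn. For the last one, note that $1-e^v$ is real only if $\Imag v\in\pi\Z$. So its argument changes by at most $2\pi$ before the passage and by at most $2\pi$ after it. It changes by less than $4$ during the passage, by Lemma~\ref{lem:passage}.

Near $L_j$ the continued branches are
$$
f(v)=\Lambda_jf_*(v+2\pi ij),\qquad\tau(v)=p_j+\Lambda_j\tau_*(v+2\pi ij),
$$
where $\Lambda_j=\exp\bigl(-2\pi i(\beta_1j+\omega M_j)\bigr)$ and $p_j$ is the value of $\tau$ at the pole $-2\pi ij$. The integer $m_j$ determines the homotopy class of the turn in the punctured strip between $L_j$ and $L_{j+1}$. Hence there are constants $\lambda_m$ and $\gamma_m$, for $|m|\le2$, such that
\begin{equation}\label{eq:recurrence}
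\Lambda_{j+1}=\lambda_{m_j}\Lambda_j,\qquad p_{j+1}=p_j+\gamma_{m_j}\Lambda_j,\qquad|\lambda_m|\ge e^{62},
\end{equation}
with $\Lambda_0=1$ and $p_0=0$. Finally, $\arg\Lambda_j=-\theta_j$, where
$$
\theta_j=2\pi\bigl(aj+(a+b)M_j\bigr).
$$

\begin{proposition}\label{pro:model}
Let $\Q\subset W$ be compact, and put $\sigma=1+t$. There are constants $c,C$, depending on $\Q$, such that the trajectories starting in $\Q$ have the following properties.
\begin{enumerate}[(a)]
\item As long as the trajectory is defined,
$$
|\Real v|\le C,\qquad c\,\sigma\,d(v)^{1/100}\le|q|\le C\sigma\,d(v)^{-1/100}.
$$
If it does not hit a pole, then it is defined for all $t\ge0$ and $\Imag v\to-\infty$.
\item Fix $v_0$, $R\ge1$ and $\varepsilon>0$. The values of $\arg q_0$ for which $d(v)\le\varepsilon$ at some time with $\sigma\le R$ are covered by $CR^{0.03}$ intervals of length $C\varepsilon^{0.99}$.
\end{enumerate}
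Moreover, for each $v_0$, among the values of $\arg q_0$ with $(v_0,q_0)\in W$:
\begin{enumerate}[(a)]
\setcounter{enumi}{2}
\item If $a/b$ is irrational, those that lead to a hit are dense.
\item If $a/b$ is rational, almost all give a trajectory with $\inf_{t\ge0}d(v(t))>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) The function
$$
G(h)=(\Imag\beta_1)h-(\Imag\omega)\log(1+e^h)
$$
satisfies $9\le G'\le11$. Taking arguments in $f=Hq$ on $L_j$, we see that
\begin{equation}\label{eq:angle}
G(h_j)-\theta_j-\psi_j\quad\text{does not depend on }j.
\end{equation}
By \eqref{eq:m}, $\theta_{j+1}-\theta_j=2\pi a>0$ if $h_j\le-1$, and $\theta_{j+1}-\theta_j=-2\pi b<0$ if $h_j\ge1$. Therefore, over any run of consecutive turns with $h_j\ge1$, the value $G(h_j)$ increases by at most $1/5$. A symmetric statement holds for runs with $h_j\le-1$. Since $|h_{j+1}-h_j|\le1/50$, we get $|h_j|\le|h_0|+2$ for all $j$. By \eqref{eq:angle}, the sequence $\theta_j$ is bounded too. Lemma~\ref{lem:turn} shows that during the $j$-th turn
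\begin{equation}\label{eq:scale}
\sigma\asymp|q_j|\asymp|\Lambda_j|\qquad\text{and}\qquad j\le C+\tfrac1{62}\log\sigma.
\end{equation}
This proves (a).

(b) We may assume that $\varepsilon$ is small. Suppose that $d(v)\le\varepsilon$ at a time $t$ of the $j$-th turn. Until that time, the turn has stayed in the union of the half-plane $\Imag v>-2\pi j$ and the disc of radius $1/2$ about $-2\pi ij$. So \eqref{eq:pole} applies with $p=p_j$, and (a) gives
\begin{equation}\label{eq:near}
|\tau(v_0)+tH-p_j|\le C\sigma\,d(v)^{0.99}.
\end{equation}
Here $|H|\asymp1$ and $t\ge c\sigma$. Thus $\arg H=\arg f(v_0)-\arg q_0$ is within $C\varepsilon^{0.99}$ of $\arg(p_j-\tau(v_0))$. By \eqref{eq:recurrence}, $p_j$ takes at most $5^j$ values. We conclude by \eqref{eq:scale}, since $(\log5)/62<0.03$.

(c) Suppose that an open interval of values of $\arg q_0$ leads to no hit. By homogeneity, the solution corresponding to its midpoint extends holomorphically, avoiding the poles, to a sector $|\arg t|<\alpha_0$ of complex time. Let $t_j\ge c|q_j|$ be the time at which it crosses $L_j$, for $j\ge1$. Consider the solution $(v^{(j)},q^{(j)})$ with initial data $(h_j+i\pi,ie^{i\psi_j})$. It is a rescaled translate of the previous one, so it extends to the sector $|\arg(t+c)|<\alpha_0$, which does not depend on $j$.

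Any initial data close to $(h_j+i\pi,ie^{i\psi_j})$ have the form $(v^{(j)}(t_*),\lambda q^{(j)}(t_*))$, with $t_*$ close to $0$ and $\lambda$ close to $1$, uniformly in $j$. The corresponding trajectory is obtained by restricting $(v^{(j)},\lambda q^{(j)})$ to the half-line $t_*+\lambda^{-1}\R^+$, which lies in the sector. Hence there is $c'>0$, independent of $j$, such that no trajectory starting on $L_0$ with $(h,\psi)$ within $c'$ of $(h_j,\psi_j)$ hits a pole. By continuity, all these trajectories have the same sequence of increments $m_j,m_{j+1},\dots$

Since the sequence $(h_j,\psi_j)$ is bounded, there are $j<j'$ such that $(h_{j'},\psi_{j'})$ is within $c'$ of $(h_j,\psi_j)$. Then the sequence of increments has period $j'-j$ from the index $j$ on. As $\theta_j$ is bounded, this forces $\theta_{j'}=\theta_j$, that is,
$$
a(j'-j)+(a+b)(M_{j'}-M_j)=0.
$$
Therefore $a/b$ is rational.

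(d) The numbers $\theta_j$ now lie in a fixed discrete subgroup $\Theta$ of $\R$. Put $\zeta_j=(\tau(v_0)-p_j)/\Lambda_j$. By \eqref{eq:recurrence},
$$
\zeta_{j+1}=(\zeta_j-\gamma_{m_j})/\lambda_{m_j}.
$$
So $\zeta_j$ approaches the compact attractor $\mathcal C$ of these five contractions. The set $\mathcal C$ has zero length, because $5e^{-62}<1$.

Suppose that a trajectory has no hit and that $\inf d(v(t))=0$. By \eqref{eq:scale} and \eqref{eq:near}, there is a sequence of times $t$, in turns $j\to\infty$, along which $\zeta_j+tH/\Lambda_j\to0$ and $|tH/\Lambda_j|\ge c$. Passing to a subsequence, $\theta_j$ is constant and $\zeta_j$ converges to a point $\zeta\in\mathcal C\setminus\{0\}$. Thus $\arg H\in\arg(-\zeta)+\Theta$ modulo $2\pi$. These values form a null set, and the values that lead to a hit are countable.
\end{proof}

\begin{proposition}\label{pro:enter}
The trajectory of almost every point of $\C^2$ enters $W$, where $v$ is taken modulo $2\pi i$.
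\end{proposition}

\begin{proof}
The points whose trajectory hits a pole form a null set, so we consider a trajectory with no hit. It has infinite arclength. By \eqref{eq:unperturbed}, an unperturbed solution with $|\psi|\le\pi-1/20$ reaches, within a bounded arclength, a point where $|\psi|\le1/100$ and $\Imag v\equiv\pi+1/2$ modulo $2\pi$. By Lemma~\ref{lem:approx}, a trajectory that never enters $W$ must therefore satisfy $|\psi-\pi|<1/20$ modulo $2\pi$ at all times outside the passages. It then crosses all the successive lines $L_j$ upwards. Between two crossings, $\Real v$ changes by at most $1$ and $|q|$ is divided by at least $e^{62}$.

The flow \eqref{eq:flow} preserves $dq\wedge dv$. Hence the return map to the section $\Imag v\equiv\pi$, which is injective, preserves the flux measure $|\Imag(1/q)|\,dh\,d\mathrm{Area}(q)$, where $h=\Real v$. Consider the points of the section with $|h|,|q|\le R$ whose trajectory behaves as above. The $j$-th return sends them into the set where $|h|\le R+j$ and $|q|\le Re^{-62j}$. The flux measure of this set tends to $0$. So these points form a null subset of the section, and the proposition follows.
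\end{proof}

We now choose $\eta_0$ so that all the above holds for $\eta<\eta_0$, and we fix $\beta$ satisfying \eqref{eq:open}.

\section{General case: tame orbits}\label{sec:tame}

Let $F(z)=z+P_\beta(z)+O(|z|^3)$. We fix a compact set $\Q\subset W$, then a small $\kappa>0$, and finally a small $\delta>0$. We study the orbits $z_n=F^n(z_0)$ with $z_0\in\delta\Q$. The implied constants in the $O$-notation may depend on $\Q$ and $\kappa$, but not on $\delta$, $n$ or $z_0$. When needed, we apply the results to a slightly larger compact set, or with $\kappa/2$ or $\kappa/4$ in place of $\kappa$.

Let $(v_n,q_n)$ be the coordinates of $z_n$, and put $\sigma_n=1+n\delta$. We choose $v_{n+1}$ close to $v_n$, and we continue $f$ and $\tau$ along the segment joining them. This defines $H_n=f(v_n)/q_n$ and $\tau_n=\tau(v_n)$. Note that $|H_0|\asymp\delta$. We use $\xi=(v_0,w)$, where $w=-\log q_0$, as coordinates for the initial point.

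\begin{definition}
Let $0<\mu\le1/10$ and $N\le\infty$. The point $z_0$ is \emph{$(\kappa,\mu)$-tame up to $N$} if, for all $n\le N$,
\begin{equation}\label{eq:tame}
d(v_n)\ge\kappa\sigma_n^{-\mu},\qquad|\Real v_n|\le1/\kappa,\qquad\delta|q_n|\ge\kappa\sigma_n^{0.99}.
\end{equation}
We say \emph{$\kappa$-tame} when $\mu=1/10$, which is the weakest of these conditions.
\end{definition}

By \eqref{eq:size}, such an orbit satisfies
\begin{equation}\label{eq:rate}
|z_n|=O\bigl(\delta\sigma_n^{-0.99+\mu}\bigr).
\end{equation}
In particular, it stays in $V$.

\begin{lemma}\label{lem:step}
If $z_0$ is $\kappa$-tame up to $N$, then it is $\kappa/2$-tame up to $N+1$, and for $n\le N$
$$
H_{n+1}=H_n\exp(e_n),\qquad\tau_{n+1}=\tau_n+H_n(1+e'_n),
$$
where $e_n=O(\delta^2\sigma_n^{-1.68})$ and $e'_n=O(\delta\sigma_n^{-0.79})$.
\end{lemma}

\begin{proof}
Write $z=z_n$, $d=d(v_n)$ and $\ell=1/q_n$. By \eqref{eq:size} and \eqref{eq:rate}, we have $|\ell|\asymp|z|d$ and $|z|/d=O(\delta\sigma_n^{-0.79})$. From the expression of $F$ we obtain
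$$
v_{n+1}-v_n=\ell+O(|z|^2),\qquad\log(q_{n+1}/q_n)=\ell g(v_n)+O(|z|^2/d).
$$
In particular $|v_{n+1}-v_n|=O(|z|d)$ and $\log(q_{n+1}/q_n)=O(|z|)$. This proves the first assertion. Since $g=O(1/d)$ and $g'=O(1/d^2)$, we also have
$$
\log\frac{f(v_{n+1})}{f(v_n)}=\ell g(v_n)+O(|z|^2/d),\qquad\tau_{n+1}-\tau_n=f(v_n)\,\ell\,\bigl(1+O(|z|/d)\bigr).
$$
Hence $e_n=O(|z|^2/d)$ and $e_n'=O(|z|/d)$.
\end{proof}

Summing the estimate for $e_n$, we get
\begin{equation}\label{eq:tail}
\log(H_N/H_n)=O(\delta\sigma_n^{-0.68})\qquad\text{for }n\le N.
\end{equation}
Thus $|H_n|\asymp\delta$. If $z_0$ is tame up to $\infty$, then $H_n$ has a limit $H_\infty$, and \eqref{eq:tail} also holds for $N=\infty$.

\begin{lemma}\label{lem:shadow}
Let $z_0$ be $\kappa$-tame up to $N\le\infty$. Let $(\tilde v,\tilde q)$ be the trajectory of \eqref{eq:flow} with $\tilde v(0)=v_0$ and $H=H_N$. Then it is defined for $0\le t\le N$, and for $n\le N$
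$$
\tilde v(n)-v_n=O(\delta\sigma_n^{-0.67}),\qquad\log(\tilde q(n)/q_n)=O(\delta\sigma_n^{-0.57}).
$$
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:step} and \eqref{eq:tail},
$$
\tau_n-\tau_0-nH_N=\sum_{m<n}(H_m-H_N+H_me_m')=O(\delta\sigma_n^{0.32}).
$$
On the other hand, $|f(v_n)|=|H_nq_n|\ge c\kappa\sigma_n^{0.99}$. So the disc about $\tau_n$ given by Lemma~\ref{lem:inverse} has radius at least $c\kappa^2\sigma_n^{0.89}$. It contains $\tau_{n+1}$ and the segment $\tau_0+[n,n+1]H_N$. Consecutive inverse branches agree, and by \eqref{eq:flat} they define $\tilde v$. Dividing the error by $|f(v_n)|$ gives the first estimate. The second one follows from $q=f(v)/H$, $g=O(1/d)$ and \eqref{eq:tail}.
\end{proof}

By homogeneity, Proposition~\ref{pro:model} applies to $(\tilde v,\delta\tilde q)$ with $\sigma=1+\delta t$. We deduce that tameness can only be lost by approaching a pole.

\begin{lemma}\label{lem:failure}
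Suppose that $N$ is the first index for which \eqref{eq:tame} fails. Then $z_0$ is $\kappa/2$-tame up to $N$, and
$$
d(v_N)<\kappa\sigma_N^{-\mu},\qquad|z_N|\ge c\,\delta\,\sigma_N^{-1+0.99\mu}.
$$
\end{lemma}

\begin{proof}
We have $N\ge1$ because $\kappa$ is small, and the first assertion is given by Lemma~\ref{lem:step}. By Lemma~\ref{lem:shadow} and Proposition~\ref{pro:model}(a),
$$
|\Real v_N|\le C,\qquad c\,\sigma_Nd(v_N)^{1/100}\le\delta|q_N|\le C\sigma_Nd(v_N)^{-1/100},
$$
with constants independent of $\kappa$. Since $d(v_N)\ge\frac\kappa2\sigma_N^{-1/10}$ and $\kappa$ is small, the last two inequalities of \eqref{eq:tame} hold. So the first one fails. The bound for $|z_N|$ follows from \eqref{eq:size}.
\end{proof}

Next we study the dependence on the initial point. Let $\xi$ be $\kappa$-tame up to $N$. For $n\le N$, put
$$
\varrho_n=c_1\min_{m\le n}\frac{d(v_m)\,\delta|q_m|}{\sigma_m}\ge c_1\kappa^2\sigma_n^{-0.11},
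$$
where $c_1$ is a small constant depending only on $\Q$. Let $\mathcal B_n$ be the ball of center $\xi$ and radius $\varrho_n$. These balls decrease with $n$.

\begin{lemma}\label{lem:stability}
For $n\le N$, every $\xi'\in\mathcal B_n$ is $\kappa/2$-tame up to $n$, and
\begin{equation}\label{eq:schwarz}
|e_n(\xi')-e_n(\xi)|=O\bigl(\delta^2\sigma_n^{-1.57}|\xi'-\xi|\bigr).
\end{equation}
\end{lemma}

\begin{proof}
If the first assertion holds for $n$, then $e_n$ and $e_n'$ are holomorphic on $\mathcal B_n$ and satisfy the bounds of Lemma~\ref{lem:step}. The Schwarz lemma then gives \eqref{eq:schwarz}, and also $|e'_n(\xi')-e'_n(\xi)|=O(\delta|\xi'-\xi|)$.

We prove the first assertion by induction, the case $n=0$ being clear. Assume that it holds for all $m<n$, and let $\xi'\in\mathcal B_n$. Summing the previous estimates, we obtain for $m\le n$
$$
\bigl|\log\bigl(H_m(\xi')/H_m(\xi)\bigr)\bigr|\le C|\xi'-\xi|,\qquad|\tau_n(\xi')-\tau_n(\xi)|\le C\sigma_n|\xi'-\xi|.
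$$
For small $\delta$, the constant $C$ depends only on $\Q$. If $c_1$ is small, then $\tau_n(\xi')$ lies in the disc about $\tau_n(\xi)$ given by Lemma~\ref{lem:inverse}. The image of $\tau_n(\xi')$ by the inverse branch is $v_n(\xi')$, because both are holomorphic on $\mathcal B_n$ and they agree near $\xi$. Hence $d(v_n)$, $f(v_n)$ and $H_n$ change by at most ten percent from $\xi$ to $\xi'$, and $v_n$ changes by at most $1/10$. This gives \eqref{eq:tame} at the index $n$, with $\kappa/2$ in place of $\kappa$.
\end{proof}

\begin{lemma}\label{lem:lipschitz}
Fix $v_0$ and $N\le\infty$. If $(v_0,w)$ and $(v_0,w')$ are $\kappa$-tame up to $N$, then
$$
|\log H_N(w')-\log H_N(w)|\ge\tfrac12|w'-w|.
$$
\end{lemma}

\begin{proof}
We have $\log H_N=\log f(v_0)+w+\sum_{n<N}e_n$. We claim that \eqref{eq:schwarz} holds for these two points and every $n<N$. If $|w'-w|<\varrho_n$, this is Lemma~\ref{lem:stability}. Otherwise $|w'-w|\ge c_1\kappa^2\sigma_n^{-0.11}$, and it suffices to bound $e_n(w)$ and $e_n(w')$ separately by Lemma~\ref{lem:step}. Summing over $n$, we see that $\sum_{n<N}e_n$ changes by $O(\delta|w'-w|)$.
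\end{proof}

Let $T\subset\delta\Q$ be the closed set of points that are $(\kappa,1/20)$-tame up to $\infty$.

\begin{proposition}\label{pro:measure}
We have $\vol(\delta\Q\setminus T)\le\bigl(C\kappa^{0.99}+O(\delta)\bigr)\delta^4$, where $C$ does not depend on $\kappa$.
\end{proposition}

\begin{proof}
On $\delta\Q$, the volume is comparable to $\delta^4$ times the Lebesgue measure in $(v_0,w)$. So we fix $v_0$ and estimate an area in the variable $w$.

For $j\ge0$, let $X_j$ be the set of those $w$ for which $(\kappa,1/20)$-tameness first fails at an index $N$ with $2^j\le\sigma_N<2^{j+1}$. Let $n_j$ be the first index with $\sigma_{n_j}\ge2^j$. For $w\in X_j$, Lemmas~\ref{lem:shadow} and~\ref{lem:failure} show that the trajectory with first integral $H_N$ satisfies $d(\tilde v(N))\le2\kappa2^{-j/20}$. By Proposition~\ref{pro:model}(b), $\arg H_N$ lies in a union of $C2^{0.03j}$ intervals of length $C(\kappa2^{-j/20})^{0.99}$, which does not depend on $w$. By \eqref{eq:tail}, $\arg H_{n_j}$ is within $O(\delta2^{-0.68j})$ of this union. Moreover, $\log|H_{n_j}|$ lies in an interval of bounded length.

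By Lemma~\ref{lem:lipschitz}, the map $w\mapsto\log H_{n_j}(w)$ has a $2$-Lipschitz inverse on $X_j$. Therefore
$$
\mathrm{Area}(X_j)\le C2^{0.03j}\Bigl(\kappa^{0.99}2^{-0.0495j}+O(\delta2^{-0.68j})\Bigr).
$$
Summing over $j$ proves the proposition.
\end{proof}

\section{Existence of parabolic curves}\label{sec:curves}

In this section we prove Theorem~\ref{th:curves}. The notation is independent of the previous sections. We may assume that $\alpha<1$. Write $F=\id+G$.

We first interpolate the iterates of $F$. For $s\in\C$, put $F_s=\id+sG$ and
$$
\Delta_s^l(z)=\sum_{h=0}^l(-1)^{l-h}\binom lhF_s^h(z),\qquad\Phi_m^s(t,z)=\sum_{l=0}^m\binom tl\Delta^l_s(z).
$$
The map $\Delta_s^l$ is obtained by applying $l$ times the operator $u\mapsto u\circ F_s-u$ to the identity. So it is divisible by $s^l$.

There is $c>0$ with the following property. If $\rho$ is small, $|z|\le2\rho$ and $|s|\le c/(l\rho^k)$, then the points $F_s^h(z)$ with $h\le l$ stay in the ball of radius $3\rho$, and $|F^h_s(z)-z|\le2h|s||G(z)|$. This follows from $\|DG\|=O(\rho^k)$ on that ball. By the Schwarz lemma in the variable $s$,
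$$
|\Delta_s^l(z)|\le l\,2^{l+1}|s|\,\bigl(l|s|\rho^k/c\bigr)^{l-1}|G(z)|.
$$
Put $c_2=c/60$. Summing over $l$, we get
\begin{equation}\label{eq:interp}
\Phi_m^s(t,z)=z+tsG(z)+O\bigl(\rho^k|G(z)|\bigr)
\end{equation}
uniformly for $1\le m\le c_2\rho^{-k}$, $|s|\le3$, $|t|\le4$ and $|z|\le2\rho$.

Consider $\Phi_\infty^s$ as a formal power series in $s$. Its coefficients are polynomial in $t$, and it equals $F_s^t$ for $t\in\N$ by Newton's formula. Hence, for all $t$,
$$
F_s\bigl(\Phi_\infty^s(t,z)\bigr)=\Phi_\infty^s(t+1,z)=\Phi_\infty^s\bigl(t,F_s(z)\bigr).
$$
It follows that the three differences
$$
F_s\bigl(\Phi_m^s(t,z)\bigr)-\Phi_m^s(t+1,z),\quad\Phi_m^s\bigl(t,F_s(z)\bigr)-\Phi_m^s(t+1,z),\quad\Phi^s_m-\Phi^s_{m-1}
$$
are divisible by $s^m$. By \eqref{eq:interp}, they are bounded by $1$ for $|s|\le3$, $|t|\le3$ and $|z|\le\rho$. So at $s=1$ they are at most $3^{-m}$.

Take $\rho_j=Cj^{-\alpha/k}\ge|z_j|$ and $m_j=\lfloor c_2\rho_j^{-k}\rfloor$. For large $j$ we have $m_{j+1}-m_j\in\{0,1\}$. The maps $\phi_j(t)=\Phi^1_{m_j}(t,z_j)$ satisfy $\phi_j(0)=z_j$ and $|\phi_j|\le2\rho_j$. Moreover, for $|t|\le3$,
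\begin{equation}\label{eq:pseudo}
|F(\phi_j(t))-\phi_{j+1}(t)|+|\phi_j(t+1)-\phi_{j+1}(t)|\le C\exp(-cj^\alpha).
\end{equation}

We now correct these errors. On the ball of radius $4\rho_j$, the map $F^{-1}$ has Lipschitz constant at most $1+Cj^{-\alpha}$. The product of these constants up to the index $N$ is at most $\exp(CN^{1-\alpha})$, and $1-\alpha<\alpha$. Put $\phi_{j,N}=F^{-(N-j)}\circ\phi_N$. Descending induction on $j$, using \eqref{eq:pseudo}, shows that for $N\ge j$ and $j$ large the map $\phi_{j,N}$ is defined, takes values in the ball of radius $3\rho_j$, and satisfies
$$
|\phi_{j,N}-\phi_j|\le C\sum_{l\ge j}\exp(Cl^{1-\alpha}-cl^\alpha)\le\exp(-c'j^\alpha).
$$
In the same way, $|\phi_{j,N+1}(t)-\phi_{j,N}(t)|$ for $|t|\le3$, and $|\phi_{j,N}(t+1)-\phi_{j+1,N+1}(t)|$ for $|t|\le2$, are at most $\exp(-c'N^\alpha)$. So $\phi_{j,N}$ converges as $N\to\infty$, and the limits $\phi_{j,\infty}$ satisfy
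$$
\phi_{j,\infty}(0)=z_j,\qquad F\circ\phi_{j,\infty}(t)=\phi_{j+1,\infty}(t)=\phi_{j,\infty}(t+1).
$$
The formula $\varphi(t+j)=\phi_{j,\infty}(t)$ therefore defines a holomorphic map near a closed half-strip $\Sigma=\{\Real t\ge j_0,\ |\Imag t|\le1\}$. It satisfies $F\circ\varphi(t)=\varphi(t+1)$ and $\varphi(j)=z_j$, and it tends to $0$ as $\Real t\to\infty$.

It remains to see that $\varphi$ is an embedding. From $|F(z)|\ge|z|(1-C|z|^k)$ we get $|z_j|\ge cj^{-1/k}$. Since the fixed point is isolated, the \L ojasiewicz inequality shows that $|G(z_j)|$ is bounded below by a negative power of $j$. Hence \eqref{eq:interp} and the Cauchy estimates give
$$
\varphi'(t+j)=G(z_j)+o(|G(z_j)|)\qquad\text{for }|t|\le2.
$$
We also have $G(z_{j+1})=G(z_j)+o(|G(z_j)|)$. So $\varphi$ is an immersion if $j_0$ is large.

Suppose that $\varphi(t)=\varphi(t')$. Then $\varphi(t+j)=\varphi(t'+j)$ for every $j\ge0$. Integrating $\varphi'$ from $t+j$ to $t'+j$ and letting $j\to\infty$, we obtain $t=t'$. In particular $\varphi$ does not vanish, since $\varphi(t)=0$ would imply $\varphi(t+1)=0$. Thus $\varphi$ extends to a continuous injection of the compact space $\Sigma\cup\{\infty\}$. The image of the interior of $\Sigma$ is a parabolic curve which contains $z_j$ for all $j>j_0$. This proves Theorem~\ref{th:curves}.

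\section{Conclusion}\label{sec:conclusion}

We return to the notation of Section~\ref{sec:tame}. The next two propositions treat the two arithmetic cases inside the trapping region.

\begin{proposition}\label{pro:irrational}
If $a/b$ is irrational, then $T\cap\Int K$ has volume zero.
\end{proposition}

\begin{proof}
Suppose not. By Fubini's theorem and Lebesgue's density theorem, there are $v_0$ and a disc $D(w_0,2\rho)$ in the variable $w$ with the following properties. The disc is contained in $K$, its center is in $T$, and $T$ fills at least $99.9$ percent of it.

We may assume that $V$ lies in the unit ball. The functions $w\mapsto\log|z_n|$ are then subharmonic and non-positive on the disc. On $T$ we have $|z_n|=O(\sigma_n^{-0.94})$, by \eqref{eq:rate}. For $w\in D(w_0,\rho)$, the set $T$ fills at least $99.6$ percent of $D(w,\rho)$. The sub-mean value inequality therefore gives
$$
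|z_n|\le C\sigma_n^{-0.93}\qquad\text{on }D(w_0,\rho).
$$
On the other hand, if $\kappa/2$-tameness first fails at the index $N$, then $|z_N|\ge c\delta\sigma_N^{-0.901}$, by Lemma~\ref{lem:failure}. Since $\delta$ is fixed, such a failure can occur in $D(w_0,\rho)$ only for $N$ below some bound. As $w_0$ is $\kappa$-tame, by continuity it does not occur at all in a smaller disc about $w_0$.

On this smaller disc, $\log H_\infty$ is holomorphic, and it is injective by Lemma~\ref{lem:lipschitz}. So $\arg H_\infty$ covers an open interval. By Lemma~\ref{lem:shadow}, none of the corresponding trajectories from $v_0$ hits a pole. This contradicts Proposition~\ref{pro:model}(c).
\end{proof}

\begin{proposition}\label{pro:rational}
If $a/b$ is rational, then the set of points of $T$ that do not belong to a parabolic domain has volume $o(\delta^4)$ as $\delta\to0$.
\end{proposition}

\begin{proof}
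For $\varepsilon>0$, let $A(v_0,\varepsilon)$ be the set of values of $\arg q_0$, with $(v_0,q_0)\in W$, whose trajectory reaches $d(v)<\varepsilon$. By Proposition~\ref{pro:model}(d), its length tends to $0$ with $\varepsilon$, for each $v_0$. Discard the points of $T$ for which the trajectory with first integral $H_\infty$ corresponds to a value in $A(v_0,\varepsilon)$. By Lemma~\ref{lem:lipschitz} and dominated convergence in $v_0$, the discarded volume is at most $\chi(\varepsilon)\delta^4$, where $\chi$ does not depend on $\delta$ and $\chi(\varepsilon)\to0$ as $\varepsilon\to0$.

Let $z_0$ be one of the remaining points, and let $\delta$ be small compared with $\varepsilon$. Lemma~\ref{lem:shadow} and Proposition~\ref{pro:model}(a) give
$$
d(v_n)\ge\varepsilon/2,\qquad\delta|q_n|\ge c\,\varepsilon^{1/100}\sigma_n\qquad\text{for all }n.
$$
So the radii $\varrho_n$ are bounded below by a positive constant independent of $\delta$. By Lemma~\ref{lem:stability}, the open ball $\mathcal B$ with this radius about $z_0$, in the coordinates $(v,w)$, consists of $\kappa/2$-tame points. Their orbits are stable, by \eqref{eq:rate}. The ball $\mathcal B$ also contains $z_1$, which is at distance $O(\delta)$ from $z_0$ in these coordinates. Hence $\bigcup_{n\ge0}F^n(\mathcal B)$ is connected, and it is a parabolic domain. We conclude by letting $\delta\to0$ and then $\varepsilon\to0$.
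\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
The orbit of a point of $T$ is stable, with $|z_n|=O(n^{-0.94})$. By Theorem~\ref{th:curves}, it is eventually contained in a parabolic curve. By Lemma~\ref{lem:shadow} and Proposition~\ref{pro:model}(a), $\Real v_n$ is bounded and $\Imag v_n\to-\infty$, while $v_{n+1}-v_n\to0$. So the orbit has no tangent direction.

Call a point \emph{good} if its orbit has these properties and, in addition,
\begin{itemize}
\item the point is not in $\Int K$, if $a/b$ is irrational;
\item its orbit enters a parabolic domain, if $a/b$ is rational.
\end{itemize}
We apply Propositions~\ref{pro:measure}, \ref{pro:irrational} and~\ref{pro:rational}, letting $\delta\to0$ and then $\kappa\to0$. This shows that, for every compact $\Q\subset W$, all the points of $\delta\Q$ are good except for a set of volume $o(\delta^4)$. Note also that, if $z\in V$ and $F(z)$ is good, then $z$ is good, since $F(\Int K)\subset\Int K$.

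Let $z^*$ be a point whose trajectory is in $W$ at a time $t^*$. We have
$$
\delta^{-1}F(\delta z)=z+\delta P_\beta(z)+O(\delta^2).
$$
By the convergence of Euler's method, the holomorphic maps $\delta^{-1}F^{\lfloor t^*/\delta\rfloor}(\delta z)$ converge to the time-$t^*$ map of the flow, uniformly near $z^*$. The intermediate iterates of $\delta z$ are $O(\delta)$, so they stay in $V$. The limit map is a biholomorphism near $z^*$. Hence $z^*$ has a neighborhood $U$ such that all the points of $\delta U$ are good except for a set of volume $o(\delta^4)$. By Proposition~\ref{pro:enter}, finitely many such neighborhoods cover the unit ball up to a set of arbitrarily small volume. So the good points have density one. This proves (i), (iii) and the first part of (ii).

Finally, let $F=\EXP(P_\beta)$ with $a/b$ irrational. By Propositions~\ref{pro:model}(c) and~\ref{pro:enter}, the points whose trajectory hits a pole are dense in $\C^2$. Such a trajectory tends to infinity in finite time, whereas the trajectory of a point of $K$ is defined for all $t\ge0$. So $K$ has empty interior.
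\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Let $S$ be the set of points with a stable orbit. By Theorem~\ref{th:main}, the set $S\setminus\Int K$ has density one.

(i) The two-dimensional components of a stable manifold are open subsets of $K$. A point of $S$ whose orbit meets one of them therefore lies in $\Int K$. The other components have volume zero, and so do their preimages. Thus almost no point of $S\setminus\Int K$ has an orbit that meets the given family.

(ii) Since $P_\beta$ vanishes only at the origin, $\id+P_\beta$ extends to an endomorphism of $\P^2$. Let $z\in S$ be a Lebesgue density point of $S$ which belongs to the Fatou set. On a small ball about $z$, every limit of the iterates equals $0$ on a set of positive volume, and hence identically. So the iterates converge to $0$ uniformly near $z$, and $z\in\Int K$. Therefore almost every point of $S\setminus\Int K$ belongs to the Julia set.
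\end{proof}

\begin{thebibliography}{99}

\bibitem{Aba} M. Abate, \emph{The residual index and the dynamics of holomorphic maps tangent to the identity}, Duke Math. J. 107 (2001).

\bibitem{AT} M. Abate, F. Tovena, \emph{Poincar\'e--Bendixson theorems for meromorphic connections and holomorphic homogeneous vector fields}, J. Differential Equations 251 (2011).

\bibitem{AYYK} J. C. Alexander, J. A. Yorke, Z. You, I. Kan, \emph{Riddled basins}, Internat. J. Bifur. Chaos 2 (1992).

\bibitem{ABT} M. Astorg, L. Boc Thaler, \emph{Dynamics of skew-products tangent to the identity}, arXiv:2204.02644.

\bibitem{Boc} L. Boc Thaler, \emph{Spiral domains and Lavaurs-type renormalization for parabolic germs of $\C^2$}, arXiv:2606.23247.

\bibitem{BC} X. Buff, A. Ch\'eritat, \emph{Quadratic Julia sets with positive area}, Ann. of Math. 176 (2012).

\bibitem{BR} X. Buff, J. Raissy, \emph{Spiralling domains in dimension 2}, announced work.

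\bibitem{DFG} E. Duryev, C. Fougeron, S. Ghazouani, \emph{Dilation surfaces and their Veech groups}, J. Mod. Dyn. 14 (2019).

\bibitem{Eca} J. \'Ecalle, \emph{Les fonctions r\'esurgentes, Tome III}, Publ. Math. Orsay, 1985.

\bibitem{GV} V. Gelfreich, A. Vieiro, \emph{Interpolating vector fields for near identity maps and averaging}, Nonlinearity 31 (2018); and \emph{On exponentially accurate approximation of a near the identity map by an autonomous flow}, preprint.

\bibitem{Hak} M. Hakim, \emph{Analytic transformations of $(\C^p,0)$ tangent to the identity}, Duke Math. J. 92 (1998).

\bibitem{Lop} L. L\'opez-Hernanz, \emph{Local dynamics of tangent to the identity biholomorphisms in dimension two}, arXiv:2610.01520.

\bibitem{LRRS} L. L\'opez-Hernanz, J. Raissy, J. Rib\'on, F. Sanz-S\'anchez, \emph{Stable manifolds of two-dimensional biholomorphisms asymptotic to formal curves}, Int. Math. Res. Not. (2021).

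\bibitem{LRSV} L. L\'opez-Hernanz, J. Rib\'on, F. Sanz S\'anchez, L. Vivas, \emph{Stable manifolds of biholomorphisms in $\C^n$ asymptotic to formal curves}, arXiv:2002.07102.

\bibitem{LR1} L. L\'opez-Hernanz, R. Rosas, \emph{Characteristic directions of two-dimensional biholomorphisms}, Compos. Math. 156 (2020).

\bibitem{LR2} L. L\'opez-Hernanz, R. Rosas, \emph{A flower theorem in dimension two}, preprint.

\bibitem{Mor} K. Morvan, \emph{A flower theorem in $\C^n$}, arXiv:2601.10235.

\bibitem{Nei} A. I. Neishtadt, \emph{The separation of motions in systems with rapidly rotating phase}, J. Appl. Math. Mech. 48 (1984).

\bibitem{NST} D. Novikov, B. Shapiro, G. Tahar, \emph{On limit sets for geodesics of meromorphic connections}, J. Dyn. Control Syst. 29 (2023).

\bibitem{Per} R. P\'erez-Marco, \emph{Sur une question de Dulac et Fatou}, C. R. Acad. Sci. Paris 321 (1995).

\bibitem{Riv} M. Rivi, \emph{Local behaviour of discrete dynamical systems}, Ph.D. thesis, Universit\`a di Firenze.

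\bibitem{Ued1} T. Ueda, \emph{Local structure of analytic transformations of two complex variables, I}, J. Math. Kyoto Univ. 26 (1986).

\bibitem{Ued2} T. Ueda, \emph{Local structure of analytic transformations of two complex variables, II}, J. Math. Kyoto Univ. 31 (1991).

\bibitem{Viv} L. Vivas, \emph{Degenerate characteristic directions for maps tangent to the identity}, Indiana Univ. Math. J. 61 (2012).

\end{thebibliography}

\end{document}
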